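\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[numbers]{natbib}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{mdef}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lcp}{\mathrm{lcp}}
\newcommand{\D}{\mathcal{D}}

\begin{document}
\title{Lottery Drafts: Constant Price of Anarchy\\ with Polynomial-Time No-Regret Learning}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We introduce the lottery draft, a simple prior-free combinatorial auction in which item bids buy probabilities and each bidder chooses how to correlate them. Any bidder with a demand oracle can achieve $\tilde O(\sqrt T)$ regret in this auction in polynomial time, against arbitrary opponents. For XOS valuations, and hence for submodular ones, the price of anarchy is at most $2e$, both at Bayes-Nash equilibria and at no-regret learning outcomes. For these classes this solves the main problem left open by the work of Devanur, Morgenstern, Syrgkanis and Weinberg on single-bid auctions: to design a simple auction that has a constant price of anarchy and whose equilibria bidders can learn efficiently. The same format has price of anarchy $O(\log\log m)$ for subadditive valuations on $m$ items, and $O(d^2)$ for valuations with complements of size $d$. For subadditive bidders with fixed, polynomially bounded integer values, a second and less natural mechanism combines efficient learning with a price of anarchy arbitrarily close to $2n/(n-1)$, where $n$ is the number of bidders.
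\end{abstract}

\section{Introduction}\label{sec:intro}

Suppose that a seller wants to divide $m$ items among $n$ bidders whose values depend on the whole bundle they receive. Bidder $i$ has a monotone {\em valuation} $v_i:2^{[m]}\to\reals_+$ with $v_i(\emptyset)=0$, and her utility is the value of her bundle $S_i$ minus her payment. The seller cares about the {\em social welfare} $SW=\sum_i v_i(S_i)$, whose largest possible value we call $\opt$. An auction is commonly judged by its {\bf price of anarchy}, the worst ratio between $\opt$ and the welfare at an equilibrium.

Devanur, Morgenstern and Syrgkanis \cite{DMS13} proposed {\bf draft auctions}, in which bidders compete for the right to choose among the remaining items. They proved a price of anarchy of $O(\log m)$ for XOS valuations and $O(\log^2 m)$ for subadditive valuations. (Appendix~\ref{app:classes} defines these classes.) Selling the items in simultaneous first price auctions does better, with a constant price of anarchy for both classes \cite{ST13,FFGL13}.

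\paragraph{Equilibria that bidders can find.}
A bound on equilibria predicts little unless bidders can reach one. The usual justification is that the bound extends to repeated play by {\em no-regret} learners, who do nearly as well as their best fixed strategy. In simultaneous item auctions this justification runs into a computational obstacle. Daskalakis and Syrgkanis \cite{DS16} showed that even a unit-demand bidder has no polynomial-time no-regret algorithm there, unless $\mathrm{NP}\subseteq\mathrm{RP}$.

Devanur, Morgenstern, Syrgkanis and Weinberg \cite{DMSW15} reduced the draft auction to the {\bf single-bid auction}, in which a strategy is essentially one number. Learning is then easy, but the price of anarchy is logarithmic. Braverman, Mao and Weinberg \cite{BMW16} proved that broad generalizations of this format cannot beat $\Omega(\log m/\log\log m)$. They identified the following as the main problem left open by \cite{DMSW15}; see also \cite{DS16}.
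\begin{quote}
\em Is there a simple, computationally efficient auction with a constant price of anarchy in which bidders can minimize regret in polynomial time?
\end{quote}
To our knowledge the question has remained open even for submodular valuations. The best guarantees with tractable play come from truthful mechanisms, where there is nothing to learn. They are $O(\log\log m)$ for XOS valuations \cite{RS26} and $O((\log\log m)^3)$ for subadditive valuations \cite{AKS21}.

\subsection*{Our Contributions}

We answer the question for XOS valuations with an auction that we call the {\bf lottery draft}. Its only parameter is a {\em rate} $q\in(0,1]$, which may be drawn at random once the bids are in. The main case is $q=1$.
\begin{enumerate}
\setlength{\itemsep}{0pt}
\item Every bidder $i$ submits a sealed bid $b_{ij}\ge0$ on every item $j$, and pays $\sum_j b_{ij}$. Let $R=[m]$.
\item Every bidder receives an independent uniform time $t_i\in[0,1]$.
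\item Bidders take turns in increasing order of time. On the turn of bidder $i$:
\begin{enumerate}
\setlength{\itemsep}{0pt}
\item Her bids are opened. If $t_i<1/e$, her turn ends and she receives nothing.
\item Let $B_{ij}$ be the total bid on $j$ of all earlier bidders. Her {\em cap} on item $j$ is
\[ x_{ij}=q\cdot\frac{b_{ij}}{b_{ij}+B_{ij}}\ \text{ if $j\in R$ and $b_{ij}>0$,}\qquad x_{ij}=0\ \text{ otherwise.}\]
\item She names a lottery over at most $m+1$ bundles that contains each item $j$ with probability at most $x_{ij}$. The auctioneer draws her bundle $S_i$ from it and removes $S_i$ from $R$.
\end{enumerate}
\end{enumerate}
The auctioneer needs no prior and no bound on the values, and solves no optimization problem. Our first theorem says that the bidders' task is also tractable. We give each bidder a {\em demand oracle} for her own valuation, which returns her favorite bundle at given item prices. This is the access that she needs in order to shop at posted prices.

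\begin{thm}\label{thm:learn}
Let a bidder with any valuation $v$, given by a demand oracle, take part in $T$ lottery drafts against arbitrary opponents. She has a deterministic polynomial-time algorithm with regret at most
\[ 6m\cdot v([m])\cdot\sqrt{T\ln(eT)}. \]
If she instead draws a fresh valuation for each auction from a fixed distribution, the same holds with $\E[v([m])]$ in place of $v([m])$, with regret measured against every map from valuations to strategies.
\end{thm}

This is ordinary regret, with no approximation factor. The algorithm uses only what the bidder sees during the auctions, and its cost does not depend on the number of possible valuations.

The next three theorems hold for Bayes-Nash equilibria with independent valuations, for coarse correlated equilibria, and for the outcomes of learning in either setting (Definition~\ref{def:eq}).

\begin{thm}\label{thm:xos}
The lottery draft with rate $1$ has price of anarchy at most $2e<5.44$ for XOS valuations.
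\end{thm}

\begin{thm}\label{thm:sub}
Let $D=\lceil\log_2\log_2(4m)\rceil$. The lottery draft with rate $2^{-2^\ell}$, where $\ell$ is uniform in $\{0,\dots,D-1\}$, has price of anarchy at most $26D=O(\log\log m)$ for subadditive valuations.
\end{thm}

\begin{thm}\label{thm:mph}
The lottery draft with rate $1/(2d)$ has price of anarchy at most $32d^2$ for MPH-$d$ valuations.
\end{thm}

In particular, XOS bidders who learn separately and in polynomial time reach an average welfare of $(\frac1{2e}-\epsilon)\opt$ within $\tilde O(n^2m^2/\epsilon^2)$ auctions (Corollary~\ref{cor:dynamics}).

We do not obtain a constant for subadditive bidders in the Bayesian setting. When valuations stay fixed, however, a different mechanism does achieve one.

\begin{thm}\label{thm:complete}
Fix $\epsilon\in(0,1/4)$. Consider $n\ge2$ bidders with fixed, integer-valued subadditive valuations satisfying $1\le v_i([m])\le H$, for a known integer $H$. There is a mechanism with nonnegative payments, in which each bidder can secure utility zero, and a polynomial $Q=Q(n,m,H)$ with the following properties.
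\begin{enumerate}
\setlength{\itemsep}{0pt}
\item The mechanism runs in time $Q$. Each bidder has an algorithm that uses her demand oracle, runs in time $\mathrm{poly}(Q,T)$, and has expected regret at most $Q\sqrt T$ against arbitrary opponents.
\item Every $\delta$-equilibrium has expected welfare at least $\left(\frac{n-1}{2n}-3\epsilon-Q\delta\right)\opt$.
\end{enumerate}
\end{thm}

The limiting factor $2$ is the best that polynomial communication allows, even without incentives \cite{DNS10}. We regard Theorem~\ref{thm:complete} only as a proof of possibility, because it relies on bidders learning to predict one another exactly. Its proof is in Appendix~\ref{app:complete}.

The lottery draft is learnable because a bidder's utility is {\em concave} in her bids, whatever her valuation and whatever the others do. This takes three ingredients. Her caps are concave in her bids. Since she picks the lottery, her value is the optimum of a linear program, which is concave in the caps and can be computed with demand queries. Finally, her bids stay sealed until her turn and do not enter the caps of earlier bidders, so they do not affect which items remain for her.

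The last ingredient seems to rule out good welfare, since no bid can stop an earlier bidder from taking an item. The random order repairs this. At rate $1$, the probability that an item survives is bounded below by a telescoping product, and in expectation a bidder's cap is at least a $1/e$ fraction of her share of {\em all} the bids on that item.

\paragraph{Illustrative example.}
Split the items into two large groups $G,G'$ of equal size, and let $v(S)=\max\{|S\cap G|,|S\cap G'|\}/|G|$. Suppose that every item is available and carries a competing bid of $\beta$, and that $q=1$. Bidding $\beta$ on each item of one group gives caps of $1/2$ there, and value $1/2$. The average of these two bid vectors costs the same and gives caps of $1/3$ everywhere. If the items were awarded independently with these probabilities, the value would fall to about $1/3$, so the utility would not be concave. In a lottery draft the bidder asks for $G$, for $G'$ and for nothing with probability $1/3$ each, and her value is $2/3$.

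\paragraph{Related work.}
The price of anarchy of item auctions was first studied in \cite{CKS08}, and \cite{RST17} surveys the area. Hardness results for finding their equilibria appear in \cite{CP14,DFK15,DS16}. The closest positive result to ours is by Daskalakis and Syrgkanis \cite{DS16}, who keep the auction and weaken no-regret learning to {\em no-envy} learning. This gives a constant fraction of the optimal welfare for XOS bidders, but the resulting play need not be close to an equilibrium. Feldman et al.\ \cite{FFMR16} study variants of the single-bid auction under restricted complements, with bounds that grow with $m$. The lottery draft is an {\em interpolation mechanism} in the sense of \cite{BMW16}, that is, a bidding phase followed by a truthful phase. Their lower bounds concern other kinds of second phase and do not apply to it.

Several of our tools are borrowed. Proportional shares with all-pay bids are Kelly's mechanism for divisible goods \cite{Kelly97}. Its efficiency is analyzed in \cite{JT04,ST13,CV16}, and its concavity is used for learning in \cite{EMN09}. Passing over the bidders before time $1/e$ comes from the secretary problem \cite{Dynkin63}, whose relevance for additive bidders is noted in \cite{BMW16}. Serving one bidder at a time under caps on her allocation probabilities is Alaei's approach to Bayesian auctions \cite{Alaei14}, where the caps are computed from the prior. Designing the rounding so that the objective becomes concave is the idea behind convex rounding \cite{DRY11}, which covers coverage and related valuations. Theorem~\ref{thm:sub} uses the deviation of Feldman et al.\ \cite{FFGL13} and the doubly exponential scales of D\"utting, Kesselheim and Lucier \cite{DKL20}. Theorem~\ref{thm:complete} uses rare audits and an argument about the first wrong report, in the tradition of Abreu and Matsushima \cite{AM92}.

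\section{Preliminaries and Notation}\label{sec:prelims}

For $p\in\reals^m$ we write $p(S)=\sum_{j\in S}p_j$. A demand oracle takes $p\ge0$ and returns a bundle maximizing $v(S)-p(S)$, together with its value. In statements about running time, values and bids are rational, and ``polynomial'' allows dependence on their bit length and on $T$.

In the {\bf Bayesian setting} the valuations $v_i\sim\D_i$ are independent, with $\E[v_i([m])]<\infty$. {\bf Complete information} is the case in which every $\D_i$ is a point mass. A {\em plan} specifies all of a bidder's actions in one run of a mechanism. In the lottery draft it consists of a bid vector and a rule that picks a lottery, given everything announced up to her turn. We write $u_i$ for her expected utility over the auctioneer's coins.

\begin{mdef}\label{def:eq}
Let $\omega$ be a random signal independent of the valuations, and let each bidder $i$ use a plan $s_i=s_i(v_i,\omega)$. This is a {\bf $\delta$-equilibrium} if there are $\delta_i\ge0$ with $\sum_i\delta_i\le\delta$ such that
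\[ \E[u_i(s_i'(v_i),s_{-i})]\le \E[u_i(s)]+\delta_i \]
for every $i$ and every map $s_i'$ from valuations to plans. The map may use fresh randomness of its own.
\end{mdef}

Mixed Bayes-Nash equilibria are $0$-equilibria, and so are the correlated and coarse correlated equilibria of the complete information setting. By a price of anarchy of at most $1/\lambda$ in Theorems~\ref{thm:xos}--\ref{thm:mph} we mean the robust statement that every $\delta$-equilibrium satisfies $\E[SW]\ge\lambda\,\E[\opt]-\delta$.

In repeated play one auction is held on each of $T$ days. The opponents' plans may depend on the past in any way, but not on the bidder's fresh valuation or sealed actions of that day. Her {\bf regret} is the most that she could have gained in total expected utility by using one fixed map $s_i'$ against the same sequence of opposing plans.

\paragraph{The value of a vector of caps.}
For $x\in[0,1]^m$, let $v^+(x)$ be the largest value of $\E[v(S)]$ over random bundles $S$ with $\Pr[j\in S]\le x_j$ for all $j$. This is the concave closure of $v$. By linear programming duality,
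\begin{equation}\label{eq:dual}
v^+(x)=\min\{z+p\cdot x \;:\; p\ge0,\ z+p(S)\ge v(S)\text{ for all }S\subseteq[m]\}.
\end{equation}
A demand oracle is a separation oracle for (\ref{eq:dual}). The ellipsoid method therefore finds an optimal $(z,p)$ and an optimal lottery in polynomial time \cite{GLS88,BN09}. The primal has $m+1$ constraints, so the lottery can be taken to have at most $m+1$ bundles. To bound $v^+$ from below we may exhibit a lottery with any number of bundles.

The {\em context} of bidder $i$ is the triple $c=(q,A,B)$. Here $B=(B_{ij})_j$, and $A$ is the set of items remaining at her turn if $t_i\ge1/e$, and is empty otherwise. A context and a bid vector $b$ determine her caps $x^c(b)$. Define
\[ U_c(b)=v_i^+(x^c(b))-b([m]). \]

\begin{obs}\label{obs:context}
Fix the opponents' plans and the auctioneer's coins. Then the context of bidder $i$ does not depend on her plan. Given the context $c$, any plan with bid vector $b$ has expected utility at most $U_c(b)$, with equality if it names an optimal lottery.
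\end{obs}
\begin{proof}
Before her turn, nothing about her plan is announced or used in a cap. After her turn, her bundle and her payment do not change.
\end{proof}

\section{Price of Anarchy Upper Bounds}\label{sec:poa}

All of our deviations name optimal lotteries, so we specify only their bids. When the deviating bidder $i$ is understood, we drop her index and write $\beta_j=\sum_{k\ne i}b_{kj}$ for the total opposing bid on item $j$. Note that $B_j\le\beta_j$ in every order. The first lemma is the standard passage from deviations to welfare, as in \cite{ST13,FFGL13}.

\begin{lem}[Deviation Lemma]\label{lem:dev}
Suppose that for every bidder, every valuation $v$ in a given class, every $O\subseteq[m]$ and every distribution of opposing plans, there is a random plan, drawn independently of the opposing plans, with expected utility at least
\begin{equation}\label{eq:dev}
\lambda\, v(O)-\E[\beta(O)].
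\end{equation}
Then for valuations in this class every $\delta$-equilibrium satisfies $\E[SW]\ge\lambda\,\E[\opt]-\delta$.
\end{lem}
\begin{proof}
Let $\pi_j=\E[\sum_k b_{kj}]$ at the equilibrium. It is finite, because bidding zero is always possible. Bidder $i$ deviates as follows. She samples fresh valuations $\tilde v_{-i}$ for the others and lets $O_i$ be her bundle in a canonical optimal allocation for $(v_i,\tilde v_{-i})$. She then uses the plan provided for $v_i$, $O_i$ and the equilibrium distribution of $s_{-i}$. Since $s_{-i}$ is independent of $(v_i,\tilde v_{-i})$,
\[ \E[u_i(s)]+\delta_i\ge\E[\lambda v_i(O_i)-\pi(O_i)]. \]
The right side is unchanged if $O_i$ is replaced by her optimal bundle for the true profile. Those bundles are disjoint, so summing over $i$ gives $\sum_i\E[u_i(s)]+\delta\ge\lambda\,\E[\opt]-\pi([m])$. Expected welfare is expected utility plus the expected revenue $\pi([m])$.
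\end{proof}

The next lemma bounds what earlier bidders can take, however they choose their lotteries.

\begin{lem}[Survival Lemma]\label{lem:survive}
Fix the rate $q$, the opponents' plans and an item $j$, and condition on $t_i=t\ge1/e$.
\begin{enumerate}
\setlength{\itemsep}{0pt}
\item[(a)] If $q=1$, then $j$ remains at the turn of bidder $i$ with probability at least $1/(et)$.
\item[(b)] For every $q$, item $j$ is taken before her turn with probability at most $q$.
\end{enumerate}
\end{lem}
\begin{proof}
Opponents who bid zero on $j$ cannot take it, so let $k$ range over the opponents with $b_{kj}>0$. Put
\[ F(u)=\sum_{k:\,t_k<u}b_{kj},\qquad \alpha_k=\frac{b_{kj}}{b_{kj}+F(t_k)}. \]
Given all the times and everything that precedes her turn, an opponent with $1/e\le t_k<t$ takes $j$ with probability at most $q\alpha_k$. No other opponent can take it before time $t$.

(a) Condition on all the times. If $F(t)=0$, the item surely remains. Otherwise it remains with probability at least
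\[ \prod_{k:\,1/e\le t_k<t}(1-\alpha_k)=\prod_{k:\,1/e\le t_k<t}\frac{F(t_k)}{F(t_k)+b_{kj}}=\frac{F(1/e)}{F(t)}, \]
since in order of time each denominator is the next numerator. Now condition only on the set of opponents with $t_k<t$. This fixes $F(t)$, and each of them has $t_k<1/e$ with probability $1/(et)$. So the ratio has expectation $1/(et)$.

(b) The probability is at most $q\int_{1/e}^1\sum_k\E[\alpha_k\mid t_k=u]\,du$. The times are independent, so
\[ \E[\alpha_k\mid t_k=u]=\E\left[\frac{b_{kj}}{F(u)}\;\middle|\; t_k<u\right]=\frac1u\,\E\left[\frac{b_{kj}\one\{t_k<u\}}{F(u)}\right], \]
where $0/0$ is read as $0$. The last fractions sum over $k$ to at most $1$. Hence the probability is at most $q\int_{1/e}^1du/u=q$.
\end{proof}

\subsection{Smoothness for XOS valuations}

\begin{proof}[Proof of Theorem~\ref{thm:xos}]
Given $v$ and $O$, choose $a\in\reals_+^m$ supported on $O$ with $a(O)=v(O)$ and $a(S)\le v(S)$ for all $S$. Any lottery with marginals exactly $x$ shows that $v^+(x)\ge a\cdot x$.

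The deviation bids $b_j=a_j/(4e)$. Fix the opposing plans. By Lemma~\ref{lem:survive}(a), an item with $a_j>0$ has expected cap
\[ \E[x_j]\ge\frac{b_j}{b_j+\beta_j}\int_{1/e}^1\frac{dt}{et}=\frac1e\cdot\frac{b_j}{b_j+\beta_j}. \]
The expected utility is therefore at least
\[ \sum_{j:\,a_j>0}\left(\frac{4b_j^2}{b_j+\beta_j}-b_j\right)\ge\sum_{j:\,a_j>0}(2b_j-\beta_j)\ge\frac{v(O)}{2e}-\beta(O). \]
The first inequality holds because $4b_j^2/y+y\ge4b_j$ for $y=b_j+\beta_j$. Lemma~\ref{lem:dev} now applies with $\lambda=1/(2e)$.
\end{proof}

This deviation does not depend on the opponents' plans. The lottery draft is thus $(\frac1{2e},1)$-smooth for XOS valuations in the sense of \cite{ST13}.

\subsection{Extension to more general valuations}

\paragraph{Subadditive valuations.}
A subadditive bidder may lose most of her value even when each item survives with constant probability. At rate $q$, however, an item is both requested by her and already taken with probability $O(q^2)$. Her loss at one rate is therefore bounded by her value at the next rate, and the losses telescope.

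\begin{proof}[Proof of Theorem~\ref{thm:sub}]
We verify (\ref{eq:dev}) with $\lambda=1/(26D)$. If $v(O)=0$ or $\E[\beta(O)]=\infty$, bidding zero suffices. Otherwise the bidder draws an independent copy $\beta'$ of $\beta$. She bids $\beta'_j+\xi$ on each $j\in O$, for a small $\xi>0$, and zero elsewhere. Her expected payment is at most $\E[\beta(O)]+m\xi$.

Let $W=\{j\in O:\beta_j'\ge\beta_j\}$. Exchanging $\beta$ and $\beta'$ gives a set with the same distribution, and the two sets cover $O$. By subadditivity, $\E[v(W)]\ge v(O)/2$.

Fix $\beta'$ and the opposing plans. This fixes $W$, and we let $f(y)=v^+(y\one_W)$. Condition also on the rate $q$ and on $t_i=t\ge1/e$, and let $R$ be the set of items remaining at her turn. Her cap is at least $q/2$ on each item of $W\cap R$. Draw $S$ from an optimal lottery for the caps $(q/2)\one_W$, independently of $R$. For each $R$, the distribution of $S\cap R$ respects her caps. By Lemma~\ref{lem:survive}(b), the random set $S\setminus R\subseteq W$ contains each item with probability at most $q^2/2$. Her expected value is therefore at least
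\[ \E[v(S\cap R)]\ge\E[v(S)]-\E[v(S\setminus R)]\ge f(q/2)-f(q^2/2). \]
The rates $q_\ell=2^{-2^\ell}$ satisfy $q_{\ell+1}=q_\ell^2$, so the average of this bound over $\ell$ is $(f(1/4)-f(q_D/2))/D$. Taking $W$ with probability $1/4$ shows that $f(1/4)\ge v(W)/4$. Since $q_D\le1/(4m)$, a lottery with caps $(q_D/2)\one_W$ is nonempty with probability at most $1/8$, and so $f(q_D/2)\le v(W)/8$.

Removing the conditioning, her expected value is at least
\[ \left(1-\frac1e\right)\frac{\E[v(W)]}{8D}\ge\left(1-\frac1e\right)\frac{v(O)}{16D}>\frac{v(O)}{26D}. \]
For small enough $\xi$, the strict inequality absorbs the term $m\xi$.
\end{proof}

\paragraph{Restricted complements.}
The choice of lottery also lets a bidder receive complementary items together.

\begin{proof}[Proof of Theorem~\ref{thm:mph}]
Given $v$ and $O$, choose a family of nonempty sets $h\subseteq O$ of size at most $d$, with weights $w_h>0$, such that $v(S)\ge\sum_{h\subseteq S}w_h$ for all $S$, with equality at $O$. Let $a_j=\sum_{h\ni j}w_h$ and consider the bids $b_j=a_j/(16d^2)$. They cost at most $v(O)/(16d)$.

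For $Y$ uniform in $[0,1]$, the random bundle $\{j:x_j>Y\}$ respects the caps and contains $h$ with probability $\min_{j\in h}x_j$. Fix the opposing plans. By Lemma~\ref{lem:survive}(b) and a union bound, with probability at least $(1-1/e)(1-dq)\ge1/4$ we have $t_i\ge1/e$ and all of $h$ remains. In that event $\min_{j\in h}x_j\ge q\max\{0,1-\sum_{j\in h}\beta_j/b_j\}$. The expected value is therefore at least
\[ \frac1{8d}\sum_hw_h\Big(1-\sum_{j\in h}\frac{\beta_j}{b_j}\Big)=\frac1{8d}\Big(v(O)-\sum_{j:\,a_j>0}\frac{a_j\beta_j}{b_j}\Big)\ge\frac{v(O)}{8d}-2d\,\beta(O), \]
and the expected utility is at least $v(O)/(16d)-2d\,\beta(O)$. Submitting these bids with probability $1/(2d)$, and zero otherwise, gives (\ref{eq:dev}) with $\lambda=1/(32d^2)$.
\end{proof}

\section{Learning in Polynomial Time}\label{sec:learn}

We begin with a fixed valuation $v$. If $v([m])=0$, bidding zero is optimal. Otherwise we choose the unit of money so that $v([m])=1$. The function $U_c$ can be arbitrarily steep at small bids, so we measure changes in a bid relative to its size.

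\begin{lem}\label{lem:grad}
Fix a context $c=(q,A,B)$ and bids $b\in(0,1]^m$. Let $x=x^c(b)$, let $(z,p)$ be optimal in (\ref{eq:dual}), and put
\begin{equation}\label{eq:g}
g_j=p_jx_j\left(1-\frac{x_j}q\right)-b_j.
\end{equation}
Then $|g_j|\le1$ for all $j$, and every $b^*\in\reals_+^m$ satisfies
\[ U_c(b^*)-U_c(b)\le\sum_jg_j\left(\frac{b_j^*}{b_j}-1\right). \]
\end{lem}
\begin{proof}
The constraint for $S=\emptyset$ gives $z\ge0$. Hence $0\le p_jx_j\le v^+(x)\le1$, and both terms of (\ref{eq:g}) lie in $[0,1]$.

Let $x^*=x^c(b^*)$. The constraints of (\ref{eq:dual}) do not involve the caps, so $v^+(x^*)\le z+p\cdot x^*=v^+(x)+p\cdot(x^*-x)$. The cap on $j$ is a concave function of the bid on $j$ over $[0,\infty)$. This includes the case $B_j=0$, where it may jump up at zero. Its derivative at $b_j>0$ is $x_j(1-x_j/q)/b_j$: this equals $qB_j/(b_j+B_j)^2$ for $j\in A$, and $0$ for $j\notin A$. Therefore
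\[ x_j^*-x_j\le x_j\left(1-\frac{x_j}q\right)\left(\frac{b_j^*}{b_j}-1\right). \]
Multiply by $p_j\ge0$, subtract $b_j^*-b_j=b_j(b_j^*/b_j-1)$, and sum over $j$.
\end{proof}

The following rule is online mirror ascent with the logarithmic barrier (see, e.g., \cite{FLLST16}). The rounding step keeps the numbers short.

\begin{mdef}[Bidding Rule]\label{def:rule}
Let $\eta_0=\sqrt{\ln(eT)/T}\le1$, and let $\eta\in[\eta_0/4,\eta_0/2]$ be a power of two. Start with $y_j=1$ for every item. On each day, bid $b_j=1/y_j$, name an optimal lottery if asked for one, and compute $g$ from (\ref{eq:g}). Then replace $y_j$ by $y_j(1-\eta g_j)$, move it to the nearest point of $[1,T]$, and round it down to a multiple of $1/T$.
\end{mdef}

Each day requires one solution of (\ref{eq:dual}), so the rule runs in polynomial time.

\begin{lem}\label{lem:regret}
For every sequence of contexts $c^1,\dots,c^T$ and every $b^*\in\reals_+^m$, the bids $b^1,\dots,b^T$ of the Bidding Rule satisfy
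\[ \sum_{r=1}^T\big(U_{c^r}(b^*)-U_{c^r}(b^r)\big)\le6m\sqrt{T\ln(eT)}. \]
\end{lem}
\begin{proof}
A vector with some $b_j^*>1$ is worse than the zero vector in every context, so assume $b^*\in[0,1]^m$. Raising each coordinate to at least $1/T$ lowers no cap and costs at most $m$ over the $T$ days. At this additive loss, assume $b^*\in[1/T,1]^m$.

Fix $j$ and let $\phi(y)=b_j^*y-\ln(b_j^*y)-1$. This function is convex and nonnegative, with its minimum at $1/b_j^*\in[1,T]$. It satisfies $\phi(1)\le\ln T$, and $|\phi'|\le1$ on $[1,T]$. Since $-\ln(1-u)\le u+u^2$ for $|u|\le1/2$,
\[ \phi\big(y_j^r(1-\eta g_j^r)\big)-\phi(y_j^r)=-\eta g_j^rb_j^*y_j^r-\ln(1-\eta g_j^r)\le-\eta g_j^r(b_j^*y_j^r-1)+\eta^2. \]
Moving to the nearest point of $[1,T]$ does not increase $\phi$, and rounding increases it by at most $1/T$. Summing over the days gives
\[ \sum_rg_j^r\left(\frac{b_j^*}{b_j^r}-1\right)\le\frac{\ln T+1}\eta+\eta T\le\frac92\sqrt{T\ln(eT)}. \]
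Sum over $j$, apply Lemma~\ref{lem:grad}, and add the loss of $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
By Observation~\ref{obs:context}, any fixed plan with bids $b^*$ would have met the same contexts as the learner. On day $r$ it would have earned at most $U_{c^r}(b^*)$ in conditional expectation, while the learner earns $U_{c^r}(b^r)$. Lemma~\ref{lem:regret}, in the original units, proves the first claim.

Now let the bidder draw a fresh valuation $v^r$ on each day $r$. She observes her contexts and stores them. For any valuation $v$, let $b^r(v)$ be the day-$r$ bid of the Bidding Rule for $v$ when it is run on the contexts $c^1,\dots,c^{r-1}$. She computes $b^r(v^r)$ from scratch, using the demand oracle for $v^r$, submits it, and names an optimal lottery. This takes polynomial time.

Consider a competing map, which we may take to be deterministic, and let $b^*(v)$ be its bids. Let $\Delta_r(v)=U_{c^r}(b^*(v))-U_{c^r}(b^r(v))$, with $U$ defined using $v$. Her regret against this map is at most $\sum_r\E[\Delta_r(v^r)]$. The function $\Delta_r$ is determined by $c^1,\dots,c^r$, and by Observation~\ref{obs:context} these contexts are independent of $v^r$. We may therefore replace every $v^r$ in this sum by a single draw $v$ that is independent of the whole process. Lemma~\ref{lem:regret} bounds $\sum_r\Delta_r(v)$ by $6m\,v([m])\sqrt{T\ln(eT)}$ in every outcome, and taking expectations completes the proof.
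\end{proof}

\begin{cor}\label{cor:dynamics}
In the setting of Theorem~\ref{thm:xos}, \ref{thm:sub} or \ref{thm:mph}, let $1/\lambda$ be the stated bound. Suppose that the valuations are fixed or are drawn afresh each day, and that all bidders use the algorithm of Theorem~\ref{thm:learn}. Then the expected average welfare over $T$ days is at least
\[ \left(\lambda-6nm\sqrt{\ln(eT)/T}\right)\E[\opt]. \]
\end{cor}
\begin{proof}
Let $\omega$ consist of a uniformly random day and the history before it. That day's valuations are independent of $\omega$. By Theorem~\ref{thm:learn}, play on that day is a $\delta$-equilibrium with $\delta_i=6m\,\E[v_i([m])]\sqrt{\ln(eT)/T}$. Finally, $v_i([m])\le\opt$ for every $i$.
\end{proof}

\section{Related Issues and Conclusion}

\paragraph{Why all-pay?}
The bidders before time $1/e$ receive nothing, but their bids limit the caps of those who follow. Charging every bid makes the revenue equal to the total competition that a deviating bidder can face, which is what Lemma~\ref{lem:dev} needs. A bidder can always secure utility zero by bidding zero. As in any all-pay auction, though, she may lose money in a particular outcome.

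\paragraph{Sequential and simultaneous auctions.}
The authors of \cite{DMS13} asked for a theoretical account of the advantages of these two kinds of auction. Our results point to a computational one. In a simultaneous auction a bidder must hedge against the many sets of items that she might win. In a draft she chooses after seeing what remains, and the choice reduces to demand queries. For XOS bidders this costs only a constant factor in welfare.

\paragraph{Other open problems.}
The main remaining question is whether the factor $\log\log m$ in Theorem~\ref{thm:sub} is necessary for efficiently learnable auctions in the Bayesian setting. We also do not know the best constant for XOS bidders. Finally, our learners reach coarse correlated equilibria, whereas single-bid auctions allow polynomial convergence to correlated equilibria. Is that stronger guarantee available in the lottery draft?

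\appendix

\section{Valuation Classes}\label{app:classes}

A valuation is {\bf submodular} if $v(S\cup S')+v(S\cap S')\le v(S)+v(S')$ for all $S,S'$. It is {\bf XOS} if it is a maximum of additive functions with nonnegative coefficients. It is {\bf subadditive} if $v(S\cup S')\le v(S)+v(S')$ for all $S,S'$. Each of these classes is contained in the next.

A valuation is {\bf MPH-$d$} \cite{FFIILS15} if it is a maximum of functions $S\mapsto\sum_{h\subseteq S}w_h$, where $h$ ranges over nonempty sets of at most $d$ items and $w_h\ge0$. The class MPH-$1$ is XOS.

\section{Omitted Proofs}\label{app:complete}

We prove Theorem~\ref{thm:complete}. One bidder is set aside to forecast the answers that the others give in an approximation algorithm, and the allocation is computed from her forecast. The others then have no reason to misreport. Her own learning problem has exponentially many actions, but a simple tree structure.

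\subsection{A protocol made of offers}

Let $\kappa=1/\lceil mn^2/\epsilon\rceil$ and $K=\lceil(H+1)/(\epsilon\kappa)\rceil$. An {\em offer} $(p,\theta)$ asks a bidder whether she will pay a fee $\theta$ for the right to buy any bundle at item prices $p$. All prices will be nonnegative multiples of $\kappa$, and all fees positive odd multiples of $\kappa/2$. The surplus $w_i(p)=\max_S(v_i(S)-p(S))$ is then a multiple of $\kappa$ in $[0,H]$. The {\em correct} answer is to accept if and only if $w_i(p)>\theta$. If the offer is carried out, the other answer loses at least $\kappa/2$.

Correct answers reveal $w_i(p)$ by a binary search of fixed length. They also reveal a demanded bundle, as follows. For each item in turn, add $H+1$ to its price, and undo the increase if the surplus falls. A bundle demanded at the final prices avoids the items whose price stayed raised, so it is also demanded at $p$. It contains every other item, since otherwise raising that item's price would not have lowered the surplus. So the items whose increase was undone form a demanded bundle.

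For a bidder $k$, the protocol $\Pi_k$ runs among the bidders $i\ne k$, starting from $p^1=0$. In each round $r=1,\dots,K$ it uses offers to find a demanded bundle $S_i^r$ at prices $p^r$ for each of them. With $N_j^r$ the number of these bundles that contain $j$, it sets
\[ p_j^{r+1}=\max\{0,\;p_j^r+\kappa(N_j^r-1)\}. \]
The protocol makes a fixed number $L=\mathrm{poly}(n,m,H)$ of offers. Every string of answers in $\{0,1\}^L$, correct or not, determines the offers and the bundles.

At the end, each bundle $S_i^r$ is assigned to bidder $i$ with weight $1/((1+\epsilon)K)$. Such a fractional allocation is {\em feasible} if every bidder and every item has total weight at most $1$. If it is infeasible, nothing is allocated. Otherwise it is rounded using the following theorem.

\begin{thm}[Feige \cite{Feige09}]\label{thm:feige}
For fixed $\epsilon>0$, there is a randomized polynomial-time procedure that rounds any feasible fractional allocation to an allocation, without access to the valuations. For subadditive valuations, its expected welfare is at least $1/2-\epsilon$ times the fractional welfare.
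\end{thm}

\begin{lem}\label{lem:protocol}
With correct answers, $\Pi_k$ has expected welfare at least $(1/2-2\epsilon)\opt_{-k}$, where $\opt_{-k}$ is the optimal welfare without bidder $k$.
\end{lem}
\begin{proof}
An item priced above $H$ is never demanded, and a price rises by at most $\kappa n\le1$ per round. So prices never exceed $H+1$. It follows that $\kappa\sum_r(N_j^r-1)\le p_j^{K+1}\le H+1$. Hence $\sum_rN_j^r\le(1+\epsilon)K$, and the fractional allocation is feasible.

Each bidder weakly prefers $S_i^r$ to her optimal bundle at prices $p^r$. Summing these inequalities gives
\[ \sum_{i\ne k}v_i(S_i^r)\ge\opt_{-k}+p^r\cdot(N^r-\one). \]
Also $\|p^{r+1}\|^2\le\|p^r\|^2+2\kappa\,p^r\cdot(N^r-\one)+\kappa^2mn^2$. Summing over $r$ shows that the average of $p^r\cdot(N^r-\one)$ is at least $-\kappa mn^2/2\ge-\epsilon$. Since $\opt_{-k}\ge1$, the fractional welfare is at least $\frac{1-\epsilon}{1+\epsilon}\opt_{-k}\ge(1-2\epsilon)\opt_{-k}$. Now apply Theorem~\ref{thm:feige}.
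\end{proof}

\subsection{The mechanism}

Let $\gamma=\epsilon\kappa/(4L)$ and $\rho=\gamma/(2HL)$. Write $\lcp$ for the length of the longest common prefix of two strings.
\begin{enumerate}
\setlength{\itemsep}{0pt}
\item Each bidder submits a sealed forecast in $\{0,1\}^L$. A uniformly random bidder $k$ is named the forecaster.
\item The offers of $\Pi_k$ are put to the others, but are not carried out. Their answers $\sigma\in\{0,1\}^L$ are announced. Then the forecast $\tau$ of bidder $k$ is opened.
\item At most one of the following happens.
\begin{enumerate}
\setlength{\itemsep}{0pt}
\item With probability $1-\epsilon$, the allocation that $\Pi_k$ produces from the answers $\tau$ is given out for free.
\item With probability $\epsilon/2$, an index $s\in[L]$ is drawn uniformly, and the $s$-th offer that $\Pi_k$ makes under the answers $\tau$ is carried out. If $s\le\lcp(\tau,\sigma)+1$, this offer was already made in step 2 and the answer $\sigma_s$ is binding. Otherwise its recipient answers now.
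\item With probability $\rho\cdot\lcp(\tau,\sigma)\le\epsilon/2$, bidder $k$ receives all the items for free.
\end{enumerate}
\end{enumerate}
The mechanism runs in time $\mathrm{poly}(n,m,H)$. Payments are nonnegative, and a bidder who declines every offer pays nothing.

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
The plan of a bidder $i\ne k$ affects her utility only in case (b), where the offer depends only on $\tau$ and $s$. Answering correctly and buying a demanded bundle is therefore optimal for her, whatever the others do. The forecaster has utility $\rho\,v_k([m])\lcp(\tau,\sigma)$, and $\sigma$ does not depend on her plan.

{\em Welfare.} Let $\sigma^k$ be the string of correct answers in $\Pi_k$. Consider the deviation in which bidder $i$ forecasts $\sigma^i$ and responds optimally to all offers. Fix a profile of plans and the forecaster $k$, and let $G$ be the sum of the $n$ bidders' gains from making this deviation alone. Only the forecaster's gain can be negative. With $a=\lcp(\sigma^k,\sigma)$ and $a'=\lcp(\tau,\sigma)$, it equals $\rho\,v_k([m])(a-a')$.
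\begin{description}
\setlength{\itemsep}{0pt}
\item[Case 1: $a'<a$.] The forecaster gains at least $\rho$, so $G\ge\rho$.
\item[Case 2: $a'\ge a$ and $a<L$.] Answer $a+1$ of $\sigma$ is incorrect, and it is binding if that index is drawn. The bidder who gave it gains at least $\frac\epsilon2\cdot\frac1L\cdot\frac\kappa2=\gamma$. The forecaster loses at most $\rho HL=\gamma/2$. So $G\ge\gamma/2\ge\rho$.
\item[Case 3: $a'=a=L$.] Then $\tau=\sigma^k$ and $G\ge0$.
\end{description}
At a $\delta$-equilibrium $\E[G]\le\delta$, so $\Pr[\tau\ne\sigma^k]\le\delta/\rho$. Moreover $\E_k[\opt_{-k}]\ge(1-1/n)\opt$. By Lemma~\ref{lem:protocol}, case (a) alone yields expected welfare at least
\[ (1-\epsilon)\left(\frac12-2\epsilon\right)\max\left\{0,\,1-\frac1n-\frac\delta\rho\right\}\opt\ge\left(\frac{n-1}{2n}-3\epsilon-\frac\delta\rho\right)\opt, \]
and $1/\rho=\mathrm{poly}(n,m,H)$.

{\em Learning.} A bidder responds optimally to all offers, using her demand oracle. She chooses her forecast by multiplicative weights \cite{FS97} over the $2^L$ strings. The reward of $\tau$ is $\lcp(\tau,\sigma)/L\in[0,1]$ on days when she is the forecaster, and $0$ on other days. The expected regret in these rewards is $O(\sqrt{LT})$ against any opponents. As $\rho HL\le1$, the same bound holds for her utility.

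It remains to sample the forecast efficiently. Let $M(u)$ count the past days on which she was the forecaster and $\sigma$ began with the string $u$. The weight of $\tau$ is $\prod_{s=1}^L\zeta^{M(\tau_1\cdots\tau_s)}$, where $\zeta>1$ is a rational base set by the learning rate. Define $Z(u)=1$ for strings of length $L$, and
\[ Z(u)=\zeta^{M(u0)}Z(u0)+\zeta^{M(u1)}Z(u1) \]
for shorter strings. If $M(u)=0$ then $Z(u)=2^{L-|u|}$, and at most $(L+1)T$ strings have $M(u)>0$. So $Z$ can be evaluated in polynomial time. The forecast is then drawn one bit at a time, extending $u$ by $0$ with probability $\zeta^{M(u0)}Z(u0)/Z(u)$ and by $1$ otherwise.
\end{proof}

\end{document}
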